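\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\la}{\lambda}
\newcommand{\Fac}{\mathrm{FAC}}
\newcommand{\Det}{\mathrm{DET}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\spr}{\mathrm{sp}}
\newcommand{\tp}{{\mathsf T}}

\begin{document}

\title{Depth and formula size of Toeplitz determinants and Schur polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Toeplitz determinants are the determinants of matrices which are constant
along diagonals. Together with their close relatives they express Pad\'e
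approximants, the remainders in Euclid's algorithm, and the Schur polynomials
of rectangles and staircases. Like all $n$ by $n$ determinants, they have
arithmetic circuits of depth $O(\log^2 n)$. We prove that polynomial size and
depth $O(\log n\,(\log\log n)^3)$ suffice, which is optimal up to the factor
$(\log\log n)^3$. For matrices of displacement rank $r$ the depth grows by
only $O(\log n\log r)$. In particular the Schur polynomials of rectangles and
staircases have formulas of size $n^{O((\log\log n)^3)}$. By contrast, any
diagram with a long run of well separated rows or columns gives a Schur
polynomial as hard as the general determinant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An arithmetic circuit computes polynomials from variables and scalars, using
gates which add or multiply two earlier values. Its \textit{size} is the
number of gates, and its \textit{depth} is the length of its longest path.
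Depth measures parallel time. It also measures the cost of writing a
polynomial as a formula, with no reuse of intermediate results: by Brent's
theorem \cite{brent}, the least depth and the logarithm of the least formula
size agree up to a constant factor.

The central example is the $n$ by $n$ determinant $\Det_n$. It has degree $n$,
so its depth is at least $\log n$. (Logarithms are to base $2$.) Csanky
\cite{csanky}, and over any field Berkowitz \cite{berk} and Chistov
\cite{chistov}, computed it in depth $O(\log^2 n)$. This gives formulas of
size $n^{O(\log n)}$.

Many determinants met in algebra have far fewer than $n^2$ parameters. A
matrix is \textit{Toeplitz} if its $(i,j)$ entry depends only on $i-j$, and
reversing its rows gives a \textit{Hankel} matrix. For a vector
$f=(f_0,\dots,f_{n-1})$, let $L(f)$ be the lower triangular Toeplitz matrix
with first column $f$. A matrix has \textit{displacement rank} at most $r$
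\cite{kkm} if it can be written
\begin{equation}\label{eq:X}
X=\sum_{i=1}^r L(f^{(i)})\,L(g^{(i)})^\tp .
\end{equation}
Toeplitz matrices have $r\le2$, and the matrices which govern Euclid's
algorithm for polynomials have bounded $r$. A second source of examples is the
Jacobi--Trudi formula
\begin{equation}\label{eq:JT}
s_\la=\det(h_{\la_i-i+j})_{i,j=1}^{\ell}
\end{equation}
for the Schur polynomial of a partition $\la=(\la_1,\dots,\la_\ell)$, in terms
of the complete symmetric polynomials $h_k$. If $\la$ is a rectangle, this is
a Toeplitz determinant.

Does such structure save depth? Borodin, von zur Gathen and Hopcroft
\cite{bgh} computed polynomial greatest common divisors in depth
$O(\log^2n)$, and von zur Gathen \cite{vzg} did the same for the whole
extended Euclidean algorithm. Later work on Toeplitz-like matrices, such as
Pan's use of Newton iteration \cite{pan}, reduced the size but kept this
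depth. Andrews and Wigderson \cite{aw} reached polynomial size formulas, even
of constant depth with unbounded fan-in, for resultants, greatest common
divisors, and inverses of Sylvester and B\'ezout matrices; see also
\cite{bkrrss}. They express these quantities through sums and products over
the roots of the input polynomials. Their results do not cover a general
Toeplitz determinant or the intermediate remainders of Euclid's algorithm. For
those we know of no earlier bound $o(\log^2 n)$.

On the side of hardness, Chaugule, Kumar, Limaye, Mohapatra, She and
Srinivasan \cite{cklmss} proved that $s_\la$ is as hard for formulas as
$\Det_\ell$ when all consecutive rows of $\la$ differ by about $\ell$ or more.
This leaves open whether rectangles and staircases are equally hard. (For
monomial symmetric polynomials there is now an almost complete classification
by shape \cite{bcdj}.)

We show that the depth of all these structured determinants is
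$(\log n)^{1+o(1)}$.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $1\le r\le 2n$. Over any infinite field, the coefficients of
the characteristic polynomial of the matrix \textup{(\ref{eq:X})} are computed
from the entries of the $f^{(i)}$ and $g^{(i)}$ by a circuit of size
$n^{O(1)}$ and depth
\[ O\bigl(\log n\,(\log r+(\log\log n)^3)\bigr). \]
\end{theorem}

So Toeplitz determinants, Hankel determinants and all subresultants have depth
$O(\log n\,(\log\log n)^3)$; see Corollary \ref{cor:euclid}. Moreover, no
family with $r=n^{o(1)}$ has the general determinant as a polynomial size
projection, unless $\Det_n$ itself has formulas of size $n^{o(\log n)}$.

For Schur polynomials we use two parameters. The \textit{progression number}
$\pr(\la)$ is the least value of $c+m$ such that
$\{\la_i-i\}_{i=1}^\ell$ is a disjoint union of $c$ arithmetic progressions of
difference $m$. It is at most $c+1$ if $\la$ has $c$ distinct parts, and at
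most $3$ for a staircase. The \textit{spread} $\spr(\la)$ is the largest $d$
such that $\la$ or its conjugate has $d$ consecutive differences
$\la_i-\la_{i+1}$ which are all at least $d$. Here $\la_{\ell+1}=0$.

\begin{theorem}\label{thm:schur}
Work over a field of characteristic $0$, and let $N\ge\max(|\la|,4)$.
\begin{itemize}
\item[(i)] $s_\la(x_1,\dots,x_N)$ has a circuit of size $N^{O(1)}$ and depth
$O\bigl(\log N\,(\log\pr(\la)+(\log\log N)^3)\bigr)$.
\item[(ii)] If $s_\la(x_1,\dots,x_N)$ has a circuit of depth $D$, then
$\Det_{\spr(\la)}$ has one of depth $D+O(\log N)$.
\end{itemize}
\end{theorem}

For example, let $p\ne0$ be a fixed polynomial with nonnegative integer
coefficients, and take $\la=(p(n),\dots,p(1))$ and $N=|\la|$. If $\deg p\le1$,
then $\pr(\la)$ is bounded, and $s_\la$ has formulas of size
$n^{O((\log\log n)^3)}$. If $\deg p\ge2$, then
$\spr(\la)\ge\lfloor n/2\rfloor$, and $s_\la$ is as hard as the determinant.

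Theorem \ref{thm:schur}(ii) uses an idea of J.-L. and R. Brylinski \cite{bb}. To compare
immanants, they pad a matrix with blocks whose only effect, by Pieri's rule,
is to strip a row or a column from the Young diagram. Repeating this exposes a
small core. The idea carries
over directly, with block sums of matrices replaced by products of generating
series. For Theorem \ref{thm:main} we work with matrix-valued Laurent
series. We pad such a series on both sides with one-sided factors whose only
effect is to strip the outer part of its band of exponents. This leaves a core
whose width is roughly the square root of the original width. Unlike the
blocks in \cite{bb}, our factors are not constant: they come from a smaller
instance of the same problem. The saving in depth arises because two such
instances in succession cost much less than twice the depth of one.

The paper runs as follows. Section \ref{sec:circuits} collects standard facts
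about circuits and Toeplitz-like matrices. Section \ref{sec:loops} states our
key result, Proposition \ref{prop:fac}, and derives a corollary on block
Toeplitz systems. Sections \ref{sec:strip}--\ref{sec:proofprop} prove the
proposition. Theorems \ref{thm:main} and \ref{thm:schur} are then proved in
Sections \ref{sec:proofmain} and \ref{sec:proofschur}.

Theorem \ref{thm:schur} does not classify every shape, since a diagram can
have large progression number and small spread. Nor do we obtain formulas of
polynomial size. The most basic remaining case is

\begin{question}
Does the $n$ by $n$ Toeplitz determinant have circuits of depth $O(\log n)$?
\end{question}

\section{Toeplitz-like matrices and circuits of small depth}
\label{sec:circuits}

We fix an infinite field $\F$. Circuits have no divisions and may use any
scalars from $\F$. A circuit can therefore be evaluated in any commutative
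$\F$-algebra. All implied constants below are absolute.

\begin{lemma}[Interpolation]\label{lem:interp}
Suppose the inputs of a circuit $C$ are polynomials in $x$ of degree at most
$D$, where $D\ge2$, given by their coefficients. Suppose the outputs we want
also have degree at most $D$ in $x$. Then their coefficients are computed by
$D+1$ parallel copies of $C$, with a linear map of depth $O(\log D)$ applied
separately to each input and to each output.
\end{lemma}

\begin{proof}
Evaluate each input at $D+1$ distinct scalars, run one copy of $C$ for each
scalar, and interpolate each output.
\end{proof}

In particular, a product of $n$ power series modulo $x^{n+1}$ is computed in
size $n^{O(1)}$ and depth $O(\log n)$. So is the inverse
$1+E+\dots+E^n$ of a series $1-E$ with constant term $1$.

\begin{lemma}[see \cite{kkm}]\label{lem:mosaic}
Suppose the rows of a square matrix $X$ are cut into $c$ intervals and its
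columns into $c'$ intervals, so that all the resulting blocks are Toeplitz.
Then $X$ has the form \textup{(\ref{eq:X})} with $r=c+c'$. Each entry of the
$f^{(i)}$ and $g^{(i)}$ is $0$, $1$, an entry of $X$, or a difference of two
entries of $X$.
\end{lemma}

\begin{proof}
Let $Z=L(0,1,0,\dots,0)$. The map $X\mapsto X-ZXZ^\tp$ is injective because
$Z$ is nilpotent. It sends $L(f)L(g)^\tp$ to $fg^\tp$, because $L(f)$ and
$L(g)$ commute with $Z$. For our $X$, the matrix $X-ZXZ^\tp$ vanishes outside
the first row of each row interval and the first column of each column
interval. Write it as a sum of $c+c'$ matrices, each supported on one of these
rows or columns.
\end{proof}

\section{Factorization formulas for loops}\label{sec:loops}

Let $R$ be a commutative $\F$-algebra. A \textit{loop} of size $r$ over $R$ is
a formal series
\[ G=I+\sum_{w\ge1}G_w\,t^w, \]
where each $G_w$ is an $r$ by $r$ matrix over $R[z,z^{-1}]$. The coefficient
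of $t^wz^a$ in an entry of $G$ is said to have \textit{order} $w$ and
\textit{exponent} $a$. We say that $G$ has \textit{band} $B$ if only exponents
with $|a|\le Bw$ occur. We call $G$ \textit{negative} if $G-I$ has only
exponents $a<0$, and \textit{positive} if it has only exponents $a\ge0$. Loops
form a group. The negative loops, the positive loops, and the loops of band
$B$ form subgroups.

The next lemma is the formal version of Wiener--Hopf factorization \cite{gk}.

\begin{lemma}\label{lem:WH}
For each loop $G$ there is a unique pair $(U,V)$, with $U$ negative and $V$
positive, such that $UGV=I$. The same holds modulo any power of $t$. A
coefficient of $U$ or $V$ of order $w\ge1$ and exponent $a$ is an integer
combination of products of coefficients of $G-I$ whose orders add up to $w$
and whose exponents add up to $a$.
\end{lemma}

\begin{proof}
The coefficient of $t^w$ in $UGV=I$ gives
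\[ U_w+V_w=-\sum U_iG_jV_l , \]
summed over $i+j+l=w$ with $i,l<w$, where $U_0=G_0=V_0=I$. The terms of
negative exponent on the right make up $U_w$, and the others make up $V_w$.
All the assertions follow by induction on $w$.
\end{proof}

We call $(U,V)$ the \textit{factorization} of $G$, and we refer to the last
assertion as \textit{homogeneity}. It shows that $U$ and $V$ have band $B$ if
$G$ does.

For integers $b,k\ge0$, let $\Fac(b,k)$ be the following problem. The inputs
are the coefficients of order $1,\dots,2^k$ of a loop of size $r$ and band
$2^b$. The outputs are the coefficients of $U$ and $V$ of the same orders. A
circuit for $\Fac(b,k)$ also handles all smaller bands. Throughout we put
$\rho=\lceil\log 2r\rceil$.

\begin{proposition}\label{prop:fac}
Let $\nu\ge2$ be an integer and let $r\le2^\nu$. Then $\Fac(\nu,\nu)$ has a
circuit of size $2^{O(\nu)}$ and depth $O(\nu(\rho+\log^3\nu))$.
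\end{proposition}

The proof occupies Sections \ref{sec:strip}--\ref{sec:proofprop}. We apply the
proposition through the classical device of turning a convolution equation on
an interval into a factorization problem of twice the size.

Let $1\le j\le n$, and let $\Pi$ be the operator on Laurent polynomials which
keeps the exponents $0,\dots,j-1$. Let $\varphi$ be an $r$ by $r$ matrix of
Laurent polynomials with exponents in $(-n,n)$. The \textit{block Toeplitz
operator} $T$ acts on columns $u$ of $r$ polynomials of degree less than $j$
by $Tu=\Pi(\varphi u)$.

\begin{corollary}\label{cor:resolvent}
Let $n\ge4$ and $r\le2n+1$. The matrix entries of $(I-tT)^{-1}$ modulo
$t^{2n+1}$ are computed from the coefficients of $\varphi$ in size $n^{O(1)}$
and depth $O(\log n\,(\log r+(\log\log n)^3))$.
\end{corollary}

\begin{proof}
For each basis vector $v$ we must solve $u=v+t\,\Pi(\varphi u)$. Let $P_+$ be
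the operator which keeps the exponents $a\ge0$, and put
\[
Y=\begin{pmatrix}I\\ z^{-j}I\end{pmatrix},\qquad
W=\begin{pmatrix}I&-z^{j}I\end{pmatrix},\qquad G=I-t\,Y\varphi W .
\]
Then $\Pi(f)=WP_+(Yf)$ for every column $f$, and $G$ is a loop of size $2r$
and band $2n$. Let $(U,V)$ be its factorization, and put
\[ \xi=V\,P_+(UY\varphi v). \]
Then $P_+\xi=\xi$. Also $G\xi=U^{-1}P_+(UY\varphi v)$ differs from
$Y\varphi v$ only in terms of negative exponent, since $U^{-1}$ is a negative
loop. So $P_+(G\xi)=P_+(Y\varphi v)$, which says that
$\xi=P_+(Y\varphi(v+tW\xi))$. Hence $u=v+tW\xi$ is the solution.

We obtain $U$ and $V$ from Proposition \ref{prop:fac} with
$\nu=\lceil\log(4n+2)\rceil$. The remaining products take polynomial size and
depth $O(\log n)$.
\end{proof}

\section{Stripping the band of a loop}\label{sec:strip}

We need a measure finer than depth. Consider a circuit whose inputs and
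outputs are coefficients of loops, so that each has an order. Let $A,s\ge0$.
We say the circuit has \textit{type} $(A,s)$ if every path from an input of
order $w$ to an output of order $m$ satisfies
\begin{equation}\label{eq:type}
w\le m\qquad\text{and}\qquad\text{length}\le A+s\log(m/w).
\end{equation}
Charging depth to the growth of degree is familiar from the depth reduction of
Valiant, Skyum, Berkowitz and Rackoff \cite{vsbr}. We will use three
properties. In the last two, $\beta\ge\rho$ is a number such that all orders,
exponents and degrees involved are at most $2^{O(\beta)}$ in absolute value.

\begin{itemize}
\item[(T1)] Composing circuits of types $(A_1,s)$ and $(A_2,s)$ gives type
$(A_1+A_2,s)$, because $\log(m/m')+\log(m'/w)=\log(m/w)$. The second circuit
may also read the original inputs.
\item[(T2)] Multiplying two loops takes size $2^{O(\beta)}$ and has type
$(O(\beta),0)$. This remains true if the loops involve one auxiliary variable
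besides $z$. The same bounds hold for deleting prescribed terms, and for
substituting powers of $z$ for the variables other than $t$.
\item[(T3)] Applying Lemma \ref{lem:interp} in an auxiliary variable adds
$O(\beta)$ to $A$, leaves $s$ unchanged, and multiplies the size by
$2^{O(\beta)}$.
\end{itemize}
The point of (T1) is that $s$ does not grow. We count inputs and outputs as
part of the size, so that the size is always at least $1$.

\begin{lemma}\label{lem:strip}
Let $b\ge k\ge1$ and $\beta=b+\rho$. Suppose $\Fac(b,k)$ has a circuit $C$ of
type $(A,s)$ and size $S$. Then $\Fac(2b-k,k)$ has a circuit of type
$(2A+O(\beta),s)$ and size $2^{O(\beta)}S$.
\end{lemma}

\begin{proof}
Put $K=2^k$ and $M=2^{b-k}$, and work modulo $t^{K+1}$. Let $G$ be a loop over
$R$ of band $2^{2b-k}=2^bM$. Write each exponent as $a=a_1M+a_0$ with
$0\le a_0<M$, and replace $z^a$ by $y^{a_1}x^{a_0}$. This gives a loop $\hat G$
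in the variable $y$, of band $2^b$, over the ring $R[x]$. The substitution
\begin{equation}\label{eq:subst}
y=z^M,\qquad x=z
\end{equation}
is a ring homomorphism which takes $\hat G$ back to $G$.

Let $(\hat U,\hat V)$ be the factorization of $\hat G$ with respect to $y$,
and put
\[ \hat J=\hat G\hat V=\hat U^{-1}. \]
Both $\hat U$ and $\hat J$ are negative loops in $y$. By homogeneity, the
terms of order $w$ in $\hat U$, $\hat V$ and $\hat J$ have degree at most
$w(M-1)$ in $x$. Let $\hat H$ be obtained from $\hat J$ by deleting all terms
in which the exponent of $y$ is less than $-K$. Let $U'$, $V'$ and $H$ be the
images of $\hat H\hat U$, $\hat V$ and $\hat H$ under (\ref{eq:subst}). Since
$\hat U\hat G\hat V=I$, we have
\begin{equation}\label{eq:strip}
U'\,G\,V'=H .
\end{equation}
We check that $V'$ is positive, that $U'$ is negative, and that $H$ has band
$2^b$.

In $\hat V$ both $y$ and $x$ have nonnegative exponents, so $V'$ is positive.
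Next,
\[ \hat H\hat U=I-(\hat J-\hat H)\hat U . \]
In every term of $(\hat J-\hat H)\hat U$ of order at most $K$, the exponent of
$y$ is less than $-K$ and the exponent of $x$ is at most $K(M-1)$. After
(\ref{eq:subst}) the exponent of $z$ is negative. So $U'$ is negative.
Finally, in $\hat H$ the exponent of $y$ lies in $[-K,0]$ and that of $x$ lies
in $[0,KM]$. So all exponents of $H$ lie in $[-KM,KM]$, and $KM=2^b$.

Let $(U'',V'')$ be the factorization of $H$. By (\ref{eq:strip}) and
uniqueness, the factorization of $G$ is $(U''U',\,V'V'')$.

Now we build the circuit. We compute $(\hat U,\hat V)$ using $C$ and
interpolation in $x$, where the degree is at most $KM$. We obtain $U'$, $V'$
and $H$ by the operations in (T2). We compute $(U'',V'')$ with one more copy of
$C$, and finish with two products. The bounds follow from (T1)--(T3).
\end{proof}

\begin{remark}
Factoring with respect to one variable at a time is natural for the
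lexicographic order on $\mathbb Z^2$, which appears in the work of Helson and
Lowdenslager \cite{hl}. The order on the exponents $a_1M+a_0$ is not
lexicographic, because sums of low digits carry into the high digit. Keeping
$K$ powers of $y$ in $\hat H$ absorbs these carries. This is why the lemma
loses $k$ from $2b$, and why it is useful only when $k$ is small compared
with $b$.
\end{remark}

\section{Raising the order of a factorization}\label{sec:newton}

To increase $k$ we use a Newton iteration of high order. The iteration is
standard. What we need from it is its effect on types.

\begin{lemma}\label{lem:newton}
Let $b,k,k'\ge0$ and $\beta=b+k+k'+\rho$. Suppose $\Fac(b+k+1,k')$ has a
circuit $C$ of type $(A,s)$ and size $S$. Then $\Fac(b,k)$ has a circuit of
size $2^{O(\beta)}S$ and type $(A',s')$, where
\[ A'=A+s+O(\beta),\qquad s'=s+\frac{A'}{\log(2^{k'}+1)} . \]
\end{lemma}

\begin{proof}
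Put $K'=2^{k'}$. Let $G$ have band $2^b$ and factorization $(U,V)$. For each
$m=1,\dots,2^k$ in turn, we build a subcircuit which computes $U_m$ and $V_m$.
Put
\[ p=\lfloor m/(K'+1)\rfloor+1,\qquad J=\lfloor m/p\rfloor . \]
Then $p\le m$ and $J\le K'$. The subcircuit reads $G_1,\dots,G_m$ and the
outputs of order less than $p$, which have already been computed.

Let $U^0$ and $V^0$ be the parts of $U$ and $V$ of order less than $p$. Then
$E=U^0GV^0$ has band $2^b$, and $E\equiv I$ modulo $t^p$. We group its terms
with a new parameter $\tau$:
\begin{equation}\label{eq:regrade}
E^\sharp=I+\sum_{j=1}^{J}\tau^j\sum_{\substack{w\le m\\ \lfloor w/p\rfloor=j}}
E_w\,t^w .
\end{equation}
We regard $E^\sharp$ as a loop over $R[t]$ whose order is the power of $\tau$.
In its term of order $j$ we have $jp\le w<2jp$. So $E^\sharp$ has band
$2^b\cdot2p\le2^{b+k+1}$.

Let $(U^\sharp,V^\sharp)$ be the factorization of $E^\sharp$, truncated after
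order $J$. By homogeneity, its terms of order $j$ are divisible by $t^{jp}$
and have degree at most $2jp\le2m$ in $t$. So we can compute them using $C$
and interpolation in $t$. In $U^\sharp E^\sharp V^\sharp-I$ only powers
$\tau^j$ with $j>J$ occur, and their coefficients are divisible by $t^{jp}$,
where $jp>m$. Now set $\tau=1$. Then $U^\sharp$ becomes a negative loop,
$V^\sharp$ becomes a positive loop, and uniqueness gives
\[ U\equiv U^\sharp U^0,\qquad V\equiv V^0V^\sharp \pmod{t^{m+1}} . \]
The subcircuit outputs the terms of order $m$ in these products. The size
bound follows, as there are $2^k$ subcircuits.

Consider a path inside this subcircuit which starts at a coefficient of order
$w'$ of $G$, $U^0$ or $V^0$. Necessarily $w'\le m$. If the path avoids the
copies of $C$, its length is $O(\beta)$. Otherwise it passes through a
coefficient of some $E_{w''}$ with $w''\ge\max(w',p)$. It enters a copy of $C$
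at order $j=\lfloor w''/p\rfloor\ge w''/2p$ and leaves at an order
$j'\le m/p$. Thus $j'/j\le2m/w'$. In both cases, for a suitable constant in
the definition of $A'$, the length is at most
\begin{equation}\label{eq:round}
A'+s\log(m/w').
\end{equation}

We now prove (\ref{eq:type}) for $(A',s')$ by induction on $m$. Take a path
from an input of order $w$ to an output of order $m$. If it enters the last
subcircuit directly from $G$, then (\ref{eq:round}) applies with $w'=w$.
Otherwise it enters from an output of order $w'\le p-1\le m/(K'+1)$. Then
$w\le w'$ by induction, and $A'\le(s'-s)\log(m/w')$ by the choice of $s'$. So
the length of the path is at most
\[
A'+s'\log(w'/w)+A'+s\log(m/w')\le A'+s'\log(m/w). \qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:fac}}\label{sec:proofprop}

We alternate Lemmas \ref{lem:strip} and \ref{lem:newton}. Each pair of steps
doubles $k$ and nearly doubles $b$ and $A$, while it only adds a modest amount
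to $s$. Put
\[
q=\lceil\log\nu\rceil+1,\qquad k_0=q^2+\lceil\rho/q\rceil,\qquad
k_i=2^ik_0,\qquad b_i=(4q-2i)k_i
\]
for $0\le i\le q$. Then $2qk_i\le b_i\le4qk_i$, and $\rho\le qk_0$, and
$qk_0=O(\rho+q^3)$. We construct circuits $C_i$ for $\Fac(b_i,k_i)$, of types
$(A_i,s_i)$.

For any $b$, the problem $\Fac(b,0)$ has a circuit of type $(1,0)$, since
$U_1$ and $V_1$ are just the two parts of $-G_1$. So Lemma \ref{lem:newton}
with $k'=0$ gives a circuit $C_0$ of size $2^{O(qk_0)}$ with
\[ A_0=O(qk_0),\qquad s_0=O(qk_0). \]

Suppose we have $C_i$, where $i<q$. Lemma \ref{lem:strip} gives a circuit for
$\Fac(2b_i-k_i,k_i)$. We have
\[ b_{i+1}+k_{i+1}+1=2b_i-2k_i+1\le2b_i-k_i . \]
So Lemma \ref{lem:newton} applies with $k'=k_i$ and gives $C_{i+1}$. In both
steps $\beta=O(qk_i)$. Hence for an absolute constant $c$ we may take
\begin{equation}\label{eq:rec}
A_{i+1}=2A_i+s_i+cqk_i,\qquad s_{i+1}=s_i+A_{i+1}/k_i .
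\end{equation}
Each stage multiplies the size by $2^{O(qk_i)}$. Since the $k_i$ double, $C_i$
has size $2^{O(qk_i)}$.

To solve (\ref{eq:rec}), put $a_i=A_i/k_i$. Then $a_0=O(q)$ and
\[ a_{i+1}=a_i+\frac{s_i}{2k_i}+\frac{cq}{2},\qquad s_{i+1}=s_i+2a_{i+1}. \]
The $a_i$ increase, so $s_i\le s_0+2qa_i$. As $k_i\ge k_0\ge q^2$, this gives
$s_i/2k_i\le O(q)+a_i/q$. Therefore $a_{i+1}\le(1+1/q)a_i+O(q)$. There are at
most $q$ stages, so $a_i=O(q^2)$ throughout. We conclude that
\begin{equation}\label{eq:sol}
A_i=O(q^2k_i),\qquad s_i=O(qk_0)=O(\rho+q^3).
\end{equation}

Let $i$ be least such that $b_i\ge2\nu+1$. It exists because
$b_q\ge2^{q+1}\ge4\nu$. We have $b_i=O(\nu)$. Indeed, if $i=0$ then
$b_0=O(\rho+q^3)=O(\nu)$, and otherwise $b_i\le2b_{i-1}\le4\nu$. So $qk_i$ and
$\nu$ agree up to a constant factor.

Apply Lemma \ref{lem:newton} once more, to $C_i$, with $b=k=\nu$ and $k'=k_i$.
We get a circuit for $\Fac(\nu,\nu)$ of size $2^{O(\nu)}$. By (\ref{eq:sol}),
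its type $(A',s')$ satisfies
\[ A'=O(q^2k_i)=O(q\nu),\qquad s'\le s_i+A'/k_i=O(\rho+q^3). \]
Replace by a scalar every gate which depends on no input. All orders lie
between $1$ and $2^\nu$, so the depth is at most
$A'+s'\nu=O(\nu(\rho+q^3))$. This proves the proposition. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

For $1\le j\le n$, let $X_j$ be the leading $j$ by $j$ submatrix of $X$. Since
the factors in (\ref{eq:X}) are triangular, $X_j$ is given by the same formula
with each factor cut down to its leading $j$ by $j$ block.

Regard $f^{(i)}$ and $g^{(i)}$ as polynomials in $z$. Let $\varphi$ be the
matrix with rows and columns indexed by $0,\dots,r$ whose only nonzero entries
are
\[ \varphi_{0i}=f^{(i)}(z),\qquad\varphi_{i0}=g^{(i)}(z^{-1})
\qquad(1\le i\le r). \]
Let $T$ be the corresponding block Toeplitz operator on polynomials of degree
less than $j$. Its $(0,i)$ block is the leading $j$ by $j$ block of
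$L(f^{(i)})$, and its $(i,0)$ block is that of $L(g^{(i)})^\tp$. Taking a Schur
complement, we see that the $(0,0)$ block of $(I-tT)^{-1}$ is
$(I-t^2X_j)^{-1}$. So Corollary \ref{cor:resolvent} computes $(I-tX_j)^{-1}$
modulo $t^{n+1}$ within the required bounds, for all $j$ in parallel.

We finish by Chistov's method \cite{chistov}. By Cramer's rule, the last
diagonal entry of $(I-tX_j)^{-1}$ is $\det(I-tX_{j-1})/\det(I-tX_j)$, where
the empty determinant is $1$. The product of these $n$ series is
$1/\det(I-tX)$. Forming the product and inverting it modulo $t^{n+1}$ takes
polynomial size and depth $O(\log n)$. The result is the polynomial
$\det(I-tX)$, which proves the theorem. \qed

\begin{corollary}\label{cor:euclid}
Each of the following is computed in size $n^{O(1)}$ and depth
$O(\log n\,(\log\log n)^3)$, and so by formulas of size
$n^{O((\log\log n)^3)}$:
\begin{itemize}
\item[(i)] the determinant and the adjugate of an $n$ by $n$ Toeplitz or
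Hankel matrix;
\item[(ii)] the coefficients of all subresultant polynomials
$R_j=u_jP+v_jQ$ of two polynomials $P,Q$ of given degrees at most $n$, and
those of their cofactors $u_j,v_j$.
\end{itemize}
\end{corollary}

\begin{proof}
Deleting a row and a column from a Toeplitz matrix leaves at most a $2$ by $2$
array of Toeplitz blocks. The Hankel case follows by reversing the rows.

Each coefficient in (ii) is, up to sign, a minor of the Sylvester matrix. It
uses an interval of rows belonging to $P$ and an interval belonging to $Q$,
possibly with one row deleted. It uses an interval of columns, possibly with
one more column. So it has at most a $3$ by $2$ array of Toeplitz blocks. In
all cases Lemma \ref{lem:mosaic} and Theorem \ref{thm:main} apply with
$r\le5$.
\end{proof}

The remainders and B\'ezout multipliers in the extended Euclidean algorithm
are scalar multiples of the $R_j,u_j,v_j$ for which $\deg R_j=j$. Pad\'e
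approximants are read off from the same data. See \cite[Ch.~5 and 6]{vzgg}.

\begin{remark}
The construction uses only $n^{O(1)}$ interpolation points. Over a finite
field we can therefore work in an extension of degree $O(\log n)$ and simulate
each of its operations in depth $O(\log\log n)$. So Theorem \ref{thm:main}
holds over every field, at the cost of one more factor $\log\log n$ in the
depth.
\end{remark}

\section{Proof of Theorem \ref{thm:schur}}\label{sec:proofschur}

(i) The polynomials $h_1,\dots,h_N$ are coefficients of
$\prod_i(1-x_iu)^{-1}$, so they are computed in polynomial size and depth
$O(\log N)$. No larger index occurs in (\ref{eq:JT}), since
$\la_1+\ell-1\le|\la|$.

Let $c+m=\pr(\la)$, and note that $\pr(\la)\le\ell+1$. Group the rows of
(\ref{eq:JT}) by the $c$ progressions, and group the columns by their residue
modulo $m$, keeping the original order within each group. Inside a block,
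moving down one row lowers the index of $h$ by $m$, and moving right one
column raises it by $m$. So every block is Toeplitz. Now Lemma
\ref{lem:mosaic} and Theorem \ref{thm:main} give (i), the case $\ell<4$ being
trivial.

\smallskip
(ii) Write $s_\la(x_1,\dots,x_N)=F(e_1,\dots,e_N)$, where the $e_k$ are the
elementary symmetric polynomials. We first show that $F$ has depth
$D+O(\log N)$. This is the method of Bl\"aser and Jindal \cite{bj}; versions
for formulas and for constant depth appear in \cite{cklmss, bkrrss}.

Let $y_1,\dots,y_N$ be the inputs of $F$, and put
\[
\chi_0(Z)=\prod_{i=1}^N(Z-i),\qquad
\chi_1(Z)=Z^N+\sum_{k=1}^N(-1)^ky_kZ^{N-k}.
\]
The polynomial $(1-\tau)\chi_0+\tau\chi_1$ has power series roots
$x_i(\tau)=i+v_i(\tau)$, where
\[
v_i=\tau\,\Phi_i(v_i),\qquad
\Phi_i(v)=\frac{(\chi_0-\chi_1)(i+v)}{\chi_0(i+v)/v}.
\]
The coefficients of the series $\Phi_i$ are affine functions of the $y_k$. By
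Lagrange inversion, the coefficient of $\tau^k$ in $v_i$ is $1/k$ times the
coefficient of $v^{k-1}$ in $\Phi_i^k$. So we can compute the $x_i(\tau)$
modulo $\tau^{N+1}$ in depth $O(\log N)$.

Substitute these truncated roots into $s_\la$, and use Lemma
\ref{lem:interp} to find the coefficients of $1,\tau,\dots,\tau^N$. They are
the coefficients of $F$ evaluated at the point
$(1-\tau)\,e(1,\dots,N)+\tau y$, which is a polynomial in $\tau$ of degree at
most $N$. Their sum is $F(y)$, as required.

For any series $H(u)=1+h_1u+h_2u^2+\cdots$ and any partition $\mu$, let
$s_\mu[H]$ be the determinant (\ref{eq:JT}) for $\mu$, formed from the
coefficients of $H$. Since $N\ge|\la|$, we have
$s_\la[H]=F(e_1,\dots,e_N)$, where now $1+\sum e_ku^k=1/H(-u)$. So $s_\la[H]$
has depth $D+O(\log N)$ as a polynomial in $h_1,\dots,h_N$. Replacing $H(u)$
by $1/H(-u)$ conjugates $\la$. With $d=\spr(\la)$, we may therefore assume
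that for some $a\ge0$
\[ \la_i-\la_{i+1}\ge d\qquad(a<i\le a+d). \]

Next we strip rows and columns, following \cite{bb}. The two Pieri rules
\cite[Ch.~I, \S5]{mac} give
\[
s_\la\bigl[H\cdot(1-yu)^{-1}\bigr]=\sum_\mu y^{|\la|-|\mu|}s_\mu[H],\qquad
s_\la\bigl[H\cdot(1+yu)\bigr]=\sum_\eta y^{|\la|-|\eta|}s_\eta[H],
\]
where $\la/\mu$ runs over horizontal strips and $\la/\eta$ over vertical
strips. Apply the first rule $a$ times. Every partition which occurs contains
$(\la_{a+1},\la_{a+2},\dots)$, and this partition occurs with a positive
integer multiplicity. So multiplying $H$ by $(1-yu)^{-a}$ and taking the top
coefficient in $y$ removes the first $a$ rows, up to a nonzero scalar. In the
same way, multiplying by $(1+y'u)^c$ and taking the top coefficient in $y'$
removes the first $c$ columns.

We do both, with $c=\la_{a+d+1}$. The two interpolations add $O(\log N)$ to
the depth, and they leave us with $s_\mu[H]$, where
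\[ \mu=(\la_{a+1}-c,\dots,\la_{a+d}-c). \]
We have $\mu_i-\mu_{i+1}\ge d$ for $1\le i\le d$, where $\mu_{d+1}=0$. Hence
the $d^2$ indices $\mu_i-i+j$ are positive and distinct. As observed in
\cite{cklmss}, the determinant $s_\mu[H]$ is then just $\Det_d$ in $d^2$ of
the variables $h_k$. This proves (ii). \qed

\end{document}
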